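\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\res}{\!\upharpoonright\!}
\newcommand{\concat}{{}^\frown}
\newcommand{\exR}{\exists^{\R}}
\newcommand{\alR}{\forall^{\R}}
\newcommand{\boldpi}[1]{\boldsymbol{\Pi}^1_{#1}}
\newcommand{\boldsigma}[1]{\boldsymbol{\Sigma}^1_{#1}}

\begin{document}

\title{The abstract Kechris--Martin theorem:\\ on Suslin cardinals of cofinality $\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
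Assume AD. We prove that a $\boldpi{1}$-like scaled pointclass is closed under unions of length less than its ordinal $\delta$ whenever $\delta$ is a successor cardinal. This solves the abstract Kechris--Martin problem at all successor cardinals. The proof uses no measures, partition properties or mice.
\end{abstract}

\section{Introduction}

The Kechris--Martin theorem \cite{KM} says that $\Pi^1_3$ is closed under quantification over $u_\omega$. It gives the representation of $\Pi^1_3$ sets over the least admissible set containing the Martin--Solovay tree, on which Zhu's higher sharps \cite{sharpI,sharpII} are built. Under AD, its boldface content is that $\boldpi{3}$ is closed under unions of length $<\boldsymbol{\delta}^1_3$. Problem 19 of \cite{AIM} asks whether every $\boldpi{1}$-like scaled pointclass $\Gamma$ is closed under unions of length less than its ordinal $\delta(\Gamma)$. The problem is raised again in the introduction of \cite{sharpI}.

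We give a positive answer whenever $\delta(\Gamma)$ is a successor cardinal (Theorem~\ref{thm:main}). Here is an equivalent statement.
\begin{quote}
\emph{Assume $\mathrm{ZF+DC+AD}$. If $\lambda$ is any Suslin cardinal of cofinality $\omega$, then an intersection of $\lambda$ many $\lambda$-Suslin sets is $\lambda$-Suslin.}
\end{quote}
The representation theorem extends to all these $\lambda$ as well (Corollary~\ref{cor:open}). Our results are boldface. They leave one case of the problem open, that in which $\delta(\Gamma)$ is weakly inaccessible and $\Gamma$ is not closed under $\exR$.

The earlier proofs depend on detailed knowledge of the ordinals at the level in question. For $\Pi^1_3$, the original proof uses sharps, and Neeman's \cite{neeman} uses mice with a Woodin cardinal. Harrington and Kechris \cite{HK} treat quantification over smaller ordinals by simulating ordinal games. The full theorem at the higher odd projective levels has been obtained from Jackson's descriptions by Atmai \cite{atmai}, and from higher level indiscernibles in the series starting with \cite{sharpI}. No comparable analysis is available at a general Suslin cardinal.

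We instead code an ordinal by a \emph{norm} which has that rank in the ordering of the first periodicity theorem. A norm whose rank has uncountable cofinality cannot be continuously raised above itself. From this we get a boundedness principle which is strong enough to run a Solovay game at every regular cardinal below $\delta(\Gamma)$. On a first reading it is enough to think of $\Gamma=\boldpi{3}$, for which Sections~\ref{sec:norms} and~\ref{sec:KM} give a short new proof.

\section{Backgrounds and preliminaries}

We work in $\mathrm{ZF+DC+AD}$ throughout. $\R$ is the Baire space. Its finite and countable powers, and $\omega\times\R$, are identified with $\R$. For $s\in\omega^{<\omega}$, $N_s$ is the set of reals extending $s$.

A \emph{pointclass} is closed under continuous preimages, and $\check\Gamma$ is the dual of $\Gamma$. The ordinal $\delta(\Gamma)$ is the supremum of the lengths of the prewellorderings of $\R$ in $\Gamma\cap\check\Gamma$. We say that $\Gamma$ is \emph{$\boldpi{1}$-like} if it is nonselfdual, is closed under $\alR$, $\wedge$ and $\vee$, and has the prewellordering property.

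By Wadge's lemma, a nonselfdual $\Gamma$ has a universal set $G$. Taking $G$ universal for subsets of $\R^2$, the set $U=\{(e,x):(e,x)\in G_e\}$ is in $\Gamma$ and has the following \emph{diagonal property}. For every $B\subseteq\R^2$ in $\Gamma$ there is $e$ such that
\[
 \forall x\ \big((e,x)\in U\leftrightarrow(e,x)\in B\big).
\]
Indeed, any $e$ with $G_e=B$ works.

Let $\{c\}$ be the partial continuous function from $\R$ to $\R$ coded by the real $c$ in the standard way \cite[7A]{mos}. The relation $\{c\}(b)=u$ is Borel, and the map $(c,b)\mapsto\{c\}(b)$ is continuous on its domain. The set $\Tot$ of codes of total functions is $\boldpi{1}$. If $g:\R^2\to\R$ is continuous, there is a continuous map $x\mapsto c(x)$ such that $\{c(x)\}(b)=g(x,b)$ for all $x,b$. By Kleene's recursion theorem, there is also a real $s$ such that $\{s\}(b)=g(s,b)$ for all $b$.

\subsection{Wellordered unions}

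\begin{theorem}[Moschovakis' Coding Lemma, {\cite[7D.5]{mos}}]\label{thm:coding}
Let $\Omega$ be a nonselfdual pointclass which contains the Borel sets and is closed under $\exR$, countable unions and countable intersections. Let $c\mapsto|c|$ map $D\subseteq\R$ onto an ordinal $\theta$, and suppose that $\{(c,c')\in D^2:|c|<|c'|\}\in\Omega$. If $(E_\xi)_{\xi<\theta}$ are nonempty sets of reals, there is $R\in\Omega$ such that
\begin{enumerate}
\item if $(c,e)\in R$, then $c\in D$ and $e\in E_{|c|}$;
\item for every $\xi<\theta$ there is $(c,e)\in R$ with $|c|=\xi$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:coding}
In the situation of Theorem~\ref{thm:coding}, let $(Y_\xi)_{\xi<\theta}$ be sets in $\Omega$. There is $Z\subseteq\R\times D$ in $\Omega$ such that for all $x$,
\[
 \{|c|:(x,c)\in Z\}=\{\xi:x\in Y_\xi\}.
\]
In particular, $\Omega$ is closed under unions of length $<\delta(\Omega)$.
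\end{corollary}
\begin{proof}
Let $G$ be universal for $\Omega$, and apply the theorem to $E_\xi=\{e:G_e=Y_\xi\}$. Put $(x,c)\in Z$ iff $\exists e\,((c,e)\in R\wedge x\in G_e)$. The union of the $Y_\xi$ is the projection of $Z$.
\end{proof}

\begin{theorem}[Martin, see {\cite[Section 2]{jackson}}]\label{thm:martin}
If $\Gamma$ is $\boldpi{1}$-like, then $\Gamma\cap\check\Gamma$ is closed under unions of length $<\delta(\Gamma)$.
\end{theorem}

\subsection{Suslin cardinals}

$S(\alpha)$ is the class of $\alpha$-Suslin sets, and $\check S(\alpha)$ is its dual. We recall the part of the classification of Suslin cardinals that we need. It is used only to verify the hypotheses of Definition~\ref{def:base} and to identify the pointclasses in Theorem~\ref{thm:main}.

\begin{theorem}[Kechris, Martin, Steel, Jackson; see \cite{KSS} and {\cite[Section 3, especially Theorem 3.28]{jackson}}]\label{thm:class}\mbox{}
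\begin{enumerate}
\item If $\alpha$ is a Suslin cardinal of uncountable cofinality, then $S(\alpha)$ is nonselfdual and is closed under $\exR$, finite intersections and wellordered unions.
\item The $\boldpi{1}$-like scaled pointclasses whose ordinal is a successor cardinal are exactly the classes $\check S(\lambda)$, for $\lambda$ a Suslin cardinal of cofinality $\omega$. The ordinal of $\check S(\lambda)$ is $\lambda^+$, which is a regular Suslin cardinal.
\item If $\lambda>\omega$ is a Suslin cardinal of cofinality $\omega$, then $\check S(\lambda)=\alR\Sigma$ for a nonselfdual $\Sigma$ of one of the following forms.
\begin{enumerate}
\item[(a)] $\Sigma$ is the class of countable unions of sets from a pointclass $\Lambda$ which contains the Borel sets and is closed under complements, finite unions and real quantifiers.
\item[(b)] $\Sigma=S(\mu)$, where $\mu$ is a Suslin cardinal of uncountable cofinality and a limit of Suslin cardinals. Here $\bigcup_{\alpha<\mu}S(\alpha)$ is closed under complements and real quantifiers.
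\item[(c)] $\Sigma=S(\nu^+)=\exR\check S(\nu)$, where $\nu$ is a Suslin cardinal of cofinality $\omega$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\section{Representations of ordinals by norms}\label{sec:norms}

\subsection{Bases}

\begin{definition}\label{def:base}
A \emph{base} is a triple $(\Lambda,\kappa,\Sigma)$, where $\Lambda,\Sigma$ are pointclasses and $\kappa$ is an infinite cardinal, such that
\begin{enumerate}
\item[(B1)] $\Lambda$ contains the Borel sets and is closed under complements, $\exists^\omega$ and unions of length $<\kappa$;
\item[(B2)] $\Sigma$ is nonselfdual, contains $\alR\Lambda$, and is closed under $\exR$, finite intersections and unions of length $\kappa$;
\item[(B3)] every set in $\Sigma$ is a union of $\kappa$ sets in $\Lambda$.
\end{enumerate}
It is a base \emph{for} the pointclass $\alR\Sigma$.
\end{definition}

For example, $(\text{Borel},\omega_1,\boldsigma{2})$ is a base for $\boldpi{3}$.

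\begin{proposition}\label{prop:base}
If $\lambda>\omega$ is a Suslin cardinal of cofinality $\omega$, then $\check S(\lambda)$ has a base.
\end{proposition}
\begin{proof}
Let $\Sigma$ be as in part 3 of Theorem~\ref{thm:class}. In case (a), $(\Lambda,\omega,\Sigma)$ is clearly a base.

In case (b), put $\Lambda=\bigcup_{\alpha<\mu}S(\alpha)$ and $\kappa=\cf(\mu)$. A sequence of fewer than $\kappa$ sets in $\Lambda$ lies in $S(\alpha)$ for a single Suslin cardinal $\alpha<\mu$. We may take $\alpha$ to have uncountable cofinality, so the union of the sequence is in $S(\alpha)$. This gives (B1). Part 1 of Theorem~\ref{thm:class} gives (B2). If $(\mu_i)_{i<\kappa}$ is cofinal in $\mu$ and $T$ is a tree on $\omega\times\mu$, then $p[T]=\bigcup_{i<\kappa}p[T\res\mu_i]$. This gives (B3).

In case (c), put $\Lambda=S(\nu)\cap\check S(\nu)$ and $\kappa=\nu^+$. Theorem~\ref{thm:martin} gives (B1). Since $\alR\Lambda\subseteq\check S(\nu)\subseteq\Sigma$, we have (B2). For (B3), let $T$ be a tree on $\omega\times\kappa$. For $\beta,\gamma<\kappa$, let $T_x^{\beta,\gamma}$ be the result of removing terminal nodes from $(T\res\beta)_x$ for $\gamma$ steps, taking intersections at limits. By induction on $\gamma$ and (B1), the set $\{x:t\in T_x^{\beta,\gamma}\}$ is in $\Lambda$ for every node $t$. There are at most $\nu$ nodes, so the process stops before $\kappa$. As $\kappa$ is regular and uncountable,
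\[
 p[T]=\bigcup_{\beta,\gamma<\kappa}\{x:T_x^{\beta,\gamma}=T_x^{\beta,\gamma+1}\neq\emptyset\},
\]
and each of these sets is in $\Lambda$.
\end{proof}

From here through Theorem~\ref{thm:abstract}, we fix a base $(\Lambda,\kappa,\Sigma)$ and put
\[
 \Gamma=\alR\Sigma,\qquad\delta=\delta(\Gamma).
\]
Both $\Sigma$ and $\check\Sigma$ contain $\Lambda$, $\boldsigma{1}$ and $\boldpi{1}$. The class $\Gamma$ inherits a universal set from $\Sigma$, so it is nonselfdual. It is closed under $\alR$ and countable intersections. It is also closed under countable unions, because
\[
 \exists n\,\forall y\ S_n(x,y)\ \leftrightarrow\ \forall y\,\exists n\ S_n(x,(y)_n).
\]
Thus Corollary~\ref{cor:coding} applies to $\check\Gamma=\exR\check\Sigma$.

\begin{lemma}\label{lem:phi}
There is $\varphi:\R\to\kappa\cup\{\infty\}$ with the following properties.
\begin{enumerate}
\item $\{u:\varphi(u)\leq\beta\}\in\Lambda$ for every $\beta<\kappa$.
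\item There is a continuous $m$ such that $\varphi(m(u,u'))=\min(\varphi(u),\varphi(u'))$ for all $u,u'$.
\item If $(B_\beta)_{\beta<\kappa}$ are sets in $\Sigma$, there is a continuous $h$ such that $\varphi(h(x))<\infty$ iff $x\in\bigcup_\beta B_\beta$. Moreover, in that case $x\in B_\beta$ for some $\beta\leq\varphi(h(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U\in\Sigma$ have the diagonal property, and write $U=\bigcup_{\beta<\kappa}U_\beta$ with $U_\beta\in\Lambda$. Let $\varphi_0(u)$ be the least $\beta$ such that $u\in U_\beta$, or $\infty$ if there is none. Put
\[
 \varphi(u)=\min_{n<\omega}\varphi_0((u)_n).
\]
Property 1 follows from (B1). For 2, let $m$ interleave two sequences of reals.

For 3, the set
\[
 B=\{(e,x):\exists\beta<\kappa\ (x\in B_\beta\wedge\beta\leq\varphi_0(e,x))\}
\]
is in $\Sigma$. Fix $e$ such that $(e,x)\in U\leftrightarrow(e,x)\in B$ for all $x$. If $(e,x)\in U$, then $x\in B_\beta$ for some $\beta\leq\varphi_0(e,x)$. If $(e,x)\notin U$, then $\varphi_0(e,x)=\infty$ and $(e,x)\notin B$, so $x$ is in no $B_\beta$. Let $h(x)$ be the constant sequence with value $(e,x)$.
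\end{proof}

Fix $\varphi$ and $m$ as in the lemma. By property 1 and (B2), the relations
\begin{equation}\label{eq:relations}
 \varphi(u)<\varphi(u'),\qquad\qquad \varphi(u)<\infty\ \wedge\ \varphi(u)\leq\varphi(u')
\end{equation}
are both in $\Sigma$.

\subsection{The hierarchy of total norms}

\begin{definition}
$\N$ is the set of functions $\psi:\R\to\kappa$ of the form $\varphi\circ f$, where $f$ is continuous. Thus members of $\N$ never take the value $\infty$. For $\psi,\psi'\in\N$, put
\begin{align*}
 \psi\preceq\psi' &\quad\text{iff there is a continuous $g$ with } \forall a\ \psi(a)\leq\psi'(g(a)),\\
 \psi\ll\psi' &\quad\text{iff there is a continuous $g$ with } \forall a\ \psi(a)<\psi'(g(a)).
\end{align*}
\end{definition}

The relation $\preceq$ is the Wadge version of the ordering in the first periodicity theorem \cite[6B]{mos}. On arbitrary norms, it has been studied as the hierarchy of norms \cite{loewe,block}. The next lemma is standard.

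\begin{lemma}\label{lem:pwo}
The relation $\preceq$ is a prewellordering of $\N$. If $\psi\not\preceq\psi'$, then $\psi'\ll\psi$.
\end{lemma}
\begin{proof}
In the game $W(\psi,\psi')$, Player I produces $a$, and Player II produces $b$ but is allowed to pass. II wins iff he completes $b$ and $\psi(a)\leq\psi'(b)$. So II has a winning strategy iff $\psi\preceq\psi'$.

Suppose I has a winning strategy. Applying it to the plays without passes, we get a map $g$ such that $\psi'(b)<\psi(g(b))$ for all $b$, and such that $g(b)\res(k+1)$ depends only on $b\res k$. This proves the second assertion, and shows that any two members of $\N$ are comparable.

If $(\psi_n)_{n<\omega}$ were strictly descending, we would have such maps $g_n$ with $\psi_{n+1}(b)<\psi_n(g_n(b))$. Filling in coordinates by recursion, we find reals $a_n$ such that $a_n=g_n(a_{n+1})$ for all $n$. Then $(\psi_n(a_n))_{n<\omega}$ is a descending sequence of ordinals.
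\end{proof}

Let $\|\psi\|$ be the rank of $\psi$ in $\preceq$, and let $\ell$ be the length of $\preceq$. For $c\in\Tot$, put $\psi_c=\varphi\circ\{c\}$. Our set of ordinal codes is
\[
 P=\{c\in\Tot:\psi_c\in\N\},\qquad\text{with } |c|=\|\psi_c\|.
\]
For $\xi<\ell$, put $P_\xi=\{c\in P:|c|\leq\xi\}$.

\begin{lemma}\label{lem:definable}
For $\xi<\ell$, both $P_\xi$ and $\{(c,c')\in P_\xi\times P_\xi:|c|<|c'|\}$ are in $\check\Gamma$.
\end{lemma}
\begin{proof}
Fix $\chi\in\N$ of rank $\xi$. Then $c\in P_\xi$ iff $c\in\Tot$ and
\[
 \exists g\in\Tot\ \ \neg\exists a\ \ \chi(\{g\}(a))<\varphi(\{c\}(a)).
\]
By \eqref{eq:relations}, this is in $\exR\check\Sigma$.

For $c,c'\in P_\xi$, we have $|c|<|c'|$ iff I has a winning strategy in $W(\psi_{c'},\psi_c)$. By \eqref{eq:relations}, the condition for II to win a run is in $\Sigma$, as a relation of $c$, $c'$ and the run. So the existence of a winning strategy for I is in $\exR\check\Sigma$.
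\end{proof}

\begin{lemma}\label{lem:length}
$\ell\geq\delta$.
\end{lemma}
\begin{proof}
Suppose $\ell<\delta$. Then $P=\bigcup_{\xi<\ell}P_\xi$ is in $\check\Gamma$, by Lemma~\ref{lem:definable} and Corollary~\ref{cor:coding}.

Let $A\in\Gamma$, say $x\in A\leftrightarrow\forall b\,S(x,b)$ with $S\in\Sigma$. By Lemma~\ref{lem:phi}, there is a continuous $h$ such that $S(x,b)\leftrightarrow\varphi(h(x,b))<\infty$. Take a continuous $x\mapsto c(x)$ with $\{c(x)\}(b)=h(x,b)$. Then $x\in A$ iff $c(x)\in P$. Hence $\Gamma\subseteq\check\Gamma$, a contradiction.
\end{proof}

\subsection{Ranks of uncountable cofinality}

The next lemma is a form of the Steel--Van Wesep theorem \cite{vanwesep}. Its extension to functions with values in a better quasi-order is due to Block \cite{block}; see also \cite{KiM}. We give a direct proof of the case we need.

\begin{lemma}\label{lem:nsd}
Suppose $\chi\in\N$ has rank $\rho$, where $\cf(\rho)>\omega$. If $\psi\in\N$ and $\psi\ll\chi$, then $\|\psi\|<\rho$.
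\end{lemma}
\begin{proof}
Suppose not. Then $\chi\preceq\psi\ll\chi$, so there is a continuous $p$ such that $\chi(a)<\chi(p(a))$ for all $a$.

For $s\in\omega^{<\omega}$, put $\chi_s(a)=\chi(s\concat a)$. Then $\chi_s\in\N$ and $\chi_s\preceq\chi$. Suppose that $\|\chi_{s\concat n}\|<\rho$ for every $n$. Since $\cf(\rho)>\omega$, there is $\chi'\in\N$ of rank $<\rho$ such that $\chi_{s\concat n}\preceq\chi'$ for every $n$. The reductions can be glued together, so $\chi_s\preceq\chi'$ and $\|\chi_s\|<\rho$. As $\|\chi_\emptyset\|=\rho$, it follows that there is a real $a^*$ such that $\|\chi_{a^*\res k}\|=\rho$ for all $k$.

For each $k$, we therefore have a continuous $g_k:\R\to N_{a^*\res k}$ such that $\chi(a)\leq\chi(g_k(a))$ for all $a$. We choose integers $k_0<k_1<\cdots$ by recursion, writing $r_n=g_{k_n}\circ p$. Given $k_0,\dots,k_n$, use continuity at $a^*$ to choose $k_{n+1}$ so that for every $i\leq n$,
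\[
 r_i\circ\cdots\circ r_n \ \text{ maps } N_{a^*\res k_{n+1}} \text{ into a set of diameter }<2^{-n}.
\]
The range of $r_{n+1}$ is contained in $N_{a^*\res k_{n+1}}$. Hence the limit
\[
 a_i=\lim_{n\to\infty}\ r_i\circ\cdots\circ r_n(a^*)
\]
exists for each $i$, and $a_i=r_i(a_{i+1})$ by continuity. But then
\[
 \chi(a_{i+1})<\chi(p(a_{i+1}))\leq\chi(a_i)
\]
for all $i$, which is impossible.
\end{proof}

\section{The abstract Kechris--Martin theorem}\label{sec:KM}

\subsection{Boundedness}

The main step is to express the boundedness of a $\check\Gamma$ set of codes by a game with payoff in $\Sigma$. As in the games of Solovay and Martin, the player whose claim is refuted at the earlier level loses.

\begin{theorem}\label{thm:bounded}
Suppose $\rho<\ell$ and $\cf(\rho)>\omega$. Let $Z\subseteq\R\times\{c\in P:|c|<\rho\}$ be in $\check\Gamma$. Then
\[
 \big\{x:\{|c|:(x,c)\in Z\}\text{ is unbounded in }\rho\big\}\in\check\Gamma.
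\]
\end{theorem}
\begin{proof}
Fix $\chi\in\N$ of rank $\rho$. Fix $C\in\check\Sigma$ such that $(x,c)\in Z\leftrightarrow\exists y\,C(x,c,y)$.

In the game $G(x)$, Player I produces a pair of reals $(f,p)$, and Player II produces a triple $v=(c,y,s)$. Informally, I claims that $\{p\}$ witnesses $\psi_f\ll\chi$. Player II claims that $y$ witnesses $(x,c)\in Z$ and that $\{s\}$ witnesses $\psi_f\preceq\psi_c$.

For $\beta<\kappa$, let $B_\beta$ be the set of $(x,f,v)$ such that at least one of the following holds:
\begin{enumerate}
\item[(i)] $\neg C(x,c,y)$, or $s\notin\Tot$;
\item[(ii)] for some $b$, both $\{c\}(\{s\}(b))$ and $\{f\}(b)$ are defined, and
\[
 \varphi\big(\{c\}(\{s\}(b))\big)=\beta<\varphi\big(\{f\}(b)\big).
\]
\end{enumerate}
Each $B_\beta$ is in $\Sigma$. Let $h$ be given by part 3 of Lemma~\ref{lem:phi} for this sequence, and put
\[
 \eta(x,f,v)=\varphi(h(x,f,v)).
\]
This is the level at which II counts as refuted. Player I wins the run iff $f,p\in\Tot$, $\eta(x,f,v)<\infty$, and
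\begin{equation}\label{eq:payoff}
 \forall b\quad \min\big(\varphi(\{f\}(b)),\ \eta(x,f,v)\big)<\chi(\{p\}(b)).
\end{equation}

\medskip\noindent\textbf{Claim 1.} \emph{The set of $(x,f,p,v)$ for which I wins is in $\Sigma$.}

For $\beta<\kappa$, the set of $(u,a)$ such that $\min(\varphi(u),\beta)<\chi(a)$ is
\[
 L_\beta=\{(u,a):\chi(a)>\beta\}\ \cup\ \bigcup_{\gamma\leq\beta}\{(u,a):\varphi(u)\leq\gamma<\chi(a)\}.
\]
It is in $\Lambda$ by (B1). Let $V_\beta$ be the set of $(f,p)\in\Tot^2$ such that
\[
 \forall b,u,a\ \big((\{f\}(b)=u\wedge\{p\}(b)=a)\to(u,a)\in L_\beta\big).
\]
Since $\alR\Lambda\subseteq\Sigma$, we have $V_\beta\in\Sigma$. Player I wins iff there is $\beta<\kappa$ such that $\eta(x,f,v)=\beta$ and $(f,p)\in V_\beta$. This is a union of $\kappa$ sets in $\Sigma$, which proves the claim.

\medskip\noindent\textbf{Claim 2.} \emph{If $\{|c|:(x,c)\in Z\}$ is bounded in $\rho$, then I has a winning strategy in $G(x)$.}

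Choose $f\in P$ such that $|f|<\rho$ and $|c|<|f|$ whenever $(x,c)\in Z$. By Lemma~\ref{lem:pwo}, there is $p\in\Tot$ such that $\{p\}$ witnesses $\psi_f\ll\chi$. Player I plays $(f,p)$ regardless of II's moves. Then \eqref{eq:payoff} holds.

Let II play $v=(c,y,s)$. If (i) fails, then $(x,c)\in Z$ and $s\in\Tot$. Since $\psi_f\not\preceq\psi_c$, there is $b$ such that $\psi_c(\{s\}(b))<\psi_f(b)$, so (ii) holds for some $\beta$. In either case $\eta(x,f,v)<\infty$, and I wins.

\medskip\noindent\textbf{Claim 3.} \emph{If $\{|c|:(x,c)\in Z\}$ is unbounded in $\rho$, then I has no winning strategy in $G(x)$.}

Suppose he has one, and let $(f_v,p_v)$ be its response to $v$. For \emph{every} $v$, the codes $f_v$ and $p_v$ are total and $\eta(x,f_v,v)<\infty$. We merge all of I's responses into one norm:
\[
 \psi(v,b)=\min\big(\varphi(\{f_v\}(b)),\ \eta(x,f_v,v)\big).
\]
This function never takes the value $\infty$, and it is the composition of $\varphi$ with the continuous map
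\[
 (v,b)\mapsto m\big(\{f_v\}(b),\ h(x,f_v,v)\big).
\]
So $\psi\in\N$. By \eqref{eq:payoff}, the continuous map $(v,b)\mapsto\{p_v\}(b)$ witnesses $\psi\ll\chi$. Lemma~\ref{lem:nsd} now gives $\|\psi\|<\rho$.

By unboundedness, there are $c,y$ such that $C(x,c,y)$ and $|c|>\|\psi\|$. By Lemma~\ref{lem:pwo}, there is a continuous $g$ such that
\begin{equation}\label{eq:strict}
 \forall v,b\quad\psi(v,b)<\psi_c(g(v,b)).
\end{equation}
By the recursion theorem, choose $s$ such that $\{s\}(b)=g((c,y,s),b)$ for all $b$. In particular $s\in\Tot$.

Let II play $v=(c,y,s)$. Since $\eta(x,f_v,v)<\infty$, the choice of $h$ gives $\beta\leq\eta(x,f_v,v)$ such that $(x,f_v,v)\in B_\beta$. Alternative (i) is false. So there is $b$ such that
\[
 \psi_c(\{s\}(b))=\beta<\varphi(\{f_v\}(b)).
\]
Then $\psi_c(g(v,b))=\beta\leq\psi(v,b)$, contradicting \eqref{eq:strict}. This proves the claim.

\medskip
By Claims 2 and 3 and determinacy, $\{|c|:(x,c)\in Z\}$ is unbounded in $\rho$ iff II has a winning strategy in $G(x)$. By Claim 1, and since $\check\Sigma$ is closed under $\alR$, this condition on $x$ is in $\exR\check\Sigma=\check\Gamma$.
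\end{proof}

\subsection{Closure under wellordered unions}

\begin{theorem}\label{thm:abstract}
If $\Gamma$ has a base, then $\Gamma$ is closed under unions of length $<\delta(\Gamma)$.
\end{theorem}
\begin{proof}
Suppose $\rho<\delta$ is least such that some union $A=\bigcup_{\xi<\rho}A_\xi$ of sets in $\Gamma$ is not in $\Gamma$. By minimality, all the proper partial unions are in $\Gamma$, so we may assume that the sequence is increasing. Minimality and closure under countable unions also show that $\rho$ is regular and uncountable. By Lemma~\ref{lem:length}, $\rho<\ell$.

By Lemma~\ref{lem:definable}, Corollary~\ref{cor:coding} applies to $\check\Gamma$ and $D=P_\rho$. Apply it with $Y_\xi=\R\setminus A_\xi$ for $\xi<\rho$ and $Y_\rho=\emptyset$. We get $Z\subseteq\R\times P_\rho$ in $\check\Gamma$ such that for all $x$,
\[
 \{|c|:(x,c)\in Z\}=\{\xi<\rho:x\notin A_\xi\}.
\]
This set is unbounded in $\rho$ iff $x\notin A$. By Theorem~\ref{thm:bounded}, $\R\setminus A\in\check\Gamma$, a contradiction.
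\end{proof}

Scales play no part in Theorem~\ref{thm:abstract}. For instance, it applies to $\alR\Sigma$ for every nonselfdual $\Sigma$ of the form (a) in Theorem~\ref{thm:class}, whether or not its sets are Suslin. For scaled pointclasses we obtain the main result.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a $\boldpi{1}$-like scaled pointclass such that $\delta(\Gamma)$ is a successor cardinal. Then $\Gamma$ is closed under unions of length $<\delta(\Gamma)$. Equivalently, for every Suslin cardinal $\lambda$ of cofinality $\omega$, $S(\lambda)$ is closed under intersections of length $\lambda$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:class}, the pointclasses in question are the classes $\check S(\lambda)$, with ordinal $\lambda^+$. If $\lambda=\omega$, the assertion is that $\boldpi{1}$ is closed under countable unions. Otherwise, combine Proposition~\ref{prop:base} and Theorem~\ref{thm:abstract}.
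\end{proof}

\begin{remark}
The bound is optimal. The argument for case (c) of Proposition~\ref{prop:base} shows that every set in $S(\lambda)$ is a union of $\lambda^+$ sets in $S(\lambda)\cap\check S(\lambda)$. So $\check S(\lambda)$ is not closed under unions of length $\lambda^+$.
\end{remark}

\subsection{The representation of $\check S(\lambda)$}

Let $\lambda$ be a Suslin cardinal of cofinality $\omega$, and put $\Gamma=\check S(\lambda)$. For a tree $T$ on $\omega\times\lambda$ and $x\in\R$, let $H(T,x)$ be the open game in which the players alternately choose ordinals below $\lambda$, and I wins iff some finite position is not in $T_x$.

\begin{corollary}\label{cor:open}
A set $A\subseteq\R$ is in $\Gamma$ iff there is a tree $T$ on $\omega\times\lambda$ such that
\[
 A=\{x:\text{I has a winning strategy in }H(T,x)\}.
\]
\end{corollary}
\begin{proof}
Suppose $\R\setminus A=p[T']$ for a tree $T'$ on $\omega\times\lambda$. Let $T$ ignore I's moves and require II's moves to stay in $T'_x$. Then I wins $H(T,x)$ iff $x\in A$.

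Conversely, let $T$ be given. Since $\lambda<\delta(\Gamma)$, there is a map $w\mapsto t_w$ from $\R$ onto the positions of even length, all of whose fibers are in $\Gamma\cap\check\Gamma$. Let $U\in\Gamma$ have the diagonal property, and let $\sigma$ be a $\Gamma$-norm on $U$. Write $u<^*u'$ for the $\Gamma$ relation
\[
 u\in U\ \wedge\ \big(u'\in U\to\sigma(u)<\sigma(u')\big).
\]
Put $(e,x,w)\in B$ iff either $t_w\notin T_x$, or there is $\alpha<\lambda$ such that
\[
 \forall w'\ \big(\exists\beta<\lambda\ \ t_{w'}=t_w\concat(\alpha,\beta)\ \to\ (e,x,w')<^*(e,x,w)\big).
\]
Fix the values of $t_w$ and $\alpha$. The antecedent then defines a set of $w'$ which is in $\check\Gamma$ by Corollary~\ref{cor:coding}. Hence $B$ is a union of $\lambda$ sets in $\Gamma$, and $B\in\Gamma$ by Theorem~\ref{thm:main}. Choose $e$ such that $(e,x,w)\in U\leftrightarrow(e,x,w)\in B$ for all $x,w$.

By induction on $\sigma$, if $(e,x,w)\in U$ then $t_w$ is a winning position for I in $H(T,x)$. We prove the converse by induction on the rank of the winning position $t_w$. Suppose $(e,x,w)\notin U$. Then $(e,x,w')<^*(e,x,w)$ just says that $(e,x,w')\in U$. Either $t_w\notin T_x$, or I has a move $\alpha$ after which every reply gives a winning position of lower rank. In both cases $(e,x,w)\in B$, using the induction hypothesis in the second. This contradicts the choice of $e$.

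Finally, fix $w_0$ with $t_{w_0}=\emptyset$. Then I wins $H(T,x)$ iff $(e,x,w_0)\in U$, and this condition on $x$ is in $\Gamma$.
\end{proof}

Open games on $\lambda$ correspond to positive inductive definitions on $\lambda$, and so to $\Sigma_1$ definitions over the next admissible set \cite{BGM}. Corollary~\ref{cor:open} is thus the boldface form, at every Suslin cardinal of cofinality $\omega$, of the Becker--Kechris--Martin representation of $\Pi^1_3$ sets \cite{KM,BK}, recalled as Theorem 2.1 in \cite{sharpII}.

\end{document}
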